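\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Singularity of Random Hypersurfaces over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a form of fixed degree $d\ge3$ in $n$ variables over $\F_q$. Assume that its coefficients are independent and do not concentrate on cosets of proper additive subgroups. We prove that the hypersurface $f=0$ is smooth with probability tending to $\prod_{j\ge1}(1-q^{-j})$ as $n\to\infty$, and we find the limiting law of the number of its singular points. For uniform coefficients this is a fixed-degree counterpart of Poonen's Bertini theorem. The same laws hold for the common zeros of $n$ random forms of any fixed degree at least two. As a consequence, a cubic form with random $\pm1$ coefficients defines a smooth complex hypersurface with probability tending to one.
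\end{abstract}

\maketitle

\section{Introduction}

Fix a prime power $q$ and an algebraic closure $\Omega$ of $\F_q$. Following Maples \cite{Map10}, we call an $\F_q$-valued random variable $\xi$ \emph{$\alpha$-dense}, where $0<\alpha<1$, if
\[
 \PP(\xi\in s+T)\le 1-\alpha
\]
for each $s\in\F_q$ and each proper additive subgroup $T$. Consider a random form $f=\sum_m\xi_m m$, where $m$ runs over the monomials of degree $d$ in $x_1,\dots,x_n$. Its singular locus $\Sing f$ is the set of projective points over $\Omega$ at which $f,\partial_1f,\dots,\partial_nf$ all vanish, and $f$ is \emph{smooth} if this set is empty. For $d=2$ and odd $q$, smoothness is the invertibility of a random symmetric matrix. This article treats all higher degrees.

\begin{theorem}\label{thm:main}
Let $d\ge3$, and let $f$ be a form of degree $d$ in $n$ variables over $\F_q$ with independent $\alpha$-dense coefficients. Then
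\[
 \PP(f\text{ is smooth})=\prod_{j=1}^\infty(1-q^{-j})+O\bigl(\exp(-cn^{1/4})\bigr),
\]
where $c>0$ and the implied constant depend only on $q$, $d$ and $\alpha$.
\end{theorem}

The closest earlier result is the Bertini theorem of Poonen \cite{Poo04}. For uniform coefficients, fixed $n$ and $d\to\infty$, it gives the limit $\prod_{j=1}^n(1-q^{-j})$. The effective form of his sieve \cite{BK12} requires $d$ to grow with $n$. Counting zeros of the discriminant, whose degree is $n(d-1)^{n-1}$, requires $q$ to be exponentially large in $n$. We know of no earlier determination of the limit for fixed $q$ and $d\ge3$, even for uniform coefficients.

The constant in Theorem~\ref{thm:main} is also the limiting probability that a matrix with independent entries is invertible. Its universality in that setting is due to Charlap, Rees and Robbins \cite{CRR90} and to Kahn and Koml\'os \cite{KK01}, and an exponential rate was given by Maples \cite{Map10}. See \cite{Ebe22,Lvo26} for extensions, and \cite{Woo17,FJSS23,She26} for symmetric matrices, where the constant is different.

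The proof also counts the singular points.

\begin{theorem}\label{thm:count}
In the setting of Theorem~\ref{thm:main}, for each $r\ge0$,
\[
 \lim_{n\to\infty}\PP(|\Sing f|=r)=q^{-r}\prod_{j=r+1}^\infty(1-q^{-j}).
\]
\end{theorem}

For prime $q$ this is the probability that a Cohen--Lenstra random $q$-group has order $q^r$. We obtain the nonlinear analogue of the theorem for non-symmetric matrices as well.

\begin{theorem}\label{thm:systems}
Let $f_1,\dots,f_n$ be forms of a fixed degree at least $2$ in $n$ variables over $\F_q$, with all coefficients independent and $\alpha$-dense. The conclusions of Theorems~\ref{thm:main} and~\ref{thm:count} hold with their common projective zero set in place of $\Sing f$.
\end{theorem}

In characteristic zero, Koml\'os \cite{Kom67} proved that a random Bernoulli matrix is invertible with probability tending to one, and Costello, Tao and Vu \cite{CTV06} did so for symmetric matrices. The rates have since been greatly sharpened; see for instance \cite{KKS95,Tik20,CJMS25,HSW26}. Hypersurfaces with random sign coefficients and growing degree were studied by Browning and Sawin \cite{BS25}. Our results extend the theorems of \cite{Kom67,CTV06} to every fixed degree.

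\begin{corollary}\label{cor:zero}
Fix a non-constant integer-valued random variable, and let all coefficients be independent copies of it. With probability tending to one as $n\to\infty$, a form of fixed degree $d\ge3$ in $n$ variables is smooth over $\mathbb C$, and $n$ forms of fixed degree at least $2$ in $n$ variables have no common zero in $\mathbb C^n\setminus\{0\}$.
\end{corollary}

The main difficulty has no counterpart for matrices. A singular matrix has a kernel vector over the ground field, whereas the singular points of $f$ might be defined only over an extension of degree exponential in $n$. A union bound cannot reach such points. Poonen excludes them by perturbing $f$ with $p$-th powers, $p$ being the characteristic, which decouples the partial derivatives. That device is unavailable when $d<p$.

We replace it by an interpolation argument, related to degree reduction in incidence geometry \cite{GK10}. For each large set $J$ of variables we construct a hypersurface that contains $\Sing f$ but depends only on the part of $f$ in the variables $J$. These hypersurfaces replace the derivatives that cannot be decoupled. This excludes every point at which the quadratic monomials in a small set of coordinates span a large space. We treat the other points with Littlewood--Offord theorems for products of subspaces, using the linear Kneser theorem of Hou, Leung and Xiang \cite{HLX02}. The division of the points into classes is modelled on the division of subspaces in \cite{Map10}.

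Our error term is weaker than the one known for matrices, since it is neither exponential nor uniform in $q$. The exponent $1/4$ comes only from the inclusion--exclusion over points of small degree.

\section{Reduction of Theorem~\ref{thm:main} to a universality statement}\label{sec:reduction}

Throughout, $q,d,\alpha$ are fixed, constants may depend on them, and $n$ is large. Subspaces, spans and their dimensions are taken over $\F_q$. For subspaces $U,V$ of a commutative algebra, $UV$ is the span of the products. By compactness there is a $\theta\in[1/q,1)$ that bounds the atoms, and the absolute values of the non-trivial Fourier coefficients, of every $\alpha$-dense variable. We put $L=\lceil\log^2n\rceil$.

A closed point $P$ of degree $e$ in projective space is represented by $e(q^e-1)$ vectors $x\in K^n$, where $K=\F_{q^e}$ is generated by the ratios of the coordinates. So there are at most $\lambda_eq^{en}$ such points, where
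\[
 \lambda_e=\frac1{e(q^e-1)}.
\]
Write $\rho(P)=\PP(P\subseteq\Sing f)$ and $W_I=\spn\{x_i:i\in I\}$.

If $A$ is a finite product of finite extensions of $\F_q$, we call $x\in A^n$ \emph{spread} if every non-zero linear functional $A\to\F_q$ is non-zero on at least $n/4$ coordinates of $x$. By Chernoff's inequality and the union bound,
\begin{equation}\label{eq:spread}
 \#\{x\in A^n:x\text{ is not spread}\}\le\exp(-cn)|A|^n\qquad\text{if }\dim A\le n^{1/4}.
\end{equation}
A closed point is spread if its representatives are. The next two lemmas are proved in Section~\ref{sec:lo}.

\begin{lemma}\label{lem:spread}
If $e=\dim A\le n^{1/4}$ and $x\in A^n$ is spread, then
\[
 \PP(f(x)=0,\ \nabla f(x)=0)=q^{-en}\bigl(1+O(\exp(-cn^2))\bigr).
\]
\end{lemma}

\begin{lemma}[Inverse theorem]\label{lem:inverse}
Let $n^{1/4}\le e\le n^{1.02}$ and $K=\F_{q^e}$. Let $g$ be a cubic form in $n$ variables with independent $\alpha$-dense coefficients. All but at most $q^{en-en^{0.72}}$ vectors $x\in K^n$ satisfy
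\[
 \max_b\PP\bigl((g(x),\nabla g(x))=b\bigr)\le2q^{-en}.
\]
\end{lemma}

We sort the closed points into four classes. Here $e$ is the degree of $P$.
\begin{description}
\item[rich] There is an $I\subseteq[n]$ with $|I|\le n^{0.6}$ and $\dim W_I^2\ge n^{1.01}$.
\item[unsaturated] $P$ is not rich, and either $e>2n^{1.01}$ or $\rho(P)>q^{-en+2en^{0.7}}$.
\item[semi-saturated] $P$ is in neither class above, and either $e\le n^{1/4}$ and $P$ is not spread, or $e>n^{1/4}$ and $\rho(P)>2q^{-en}$.
\item[saturated] All other points.
\end{description}
By Lemma~\ref{lem:spread}, every saturated point has $\rho(P)\le2q^{-en}$, and the saturated points of degree at most $n^{1/4}$ are exactly the spread ones.

\begin{proposition}\label{prop:universal}
\textup{(i)} With probability $1-O(\exp(-cn))$, every closed point of $\Sing f$ is saturated.

\textup{(ii)} If $e_1+\dots+e_r\le n^{1/4}$, the expected number of ordered tuples of distinct saturated points of $\Sing f$ with degrees $e_1,\dots,e_r$ is $\lambda_{e_1}\cdots\lambda_{e_r}+O(\exp(-cn))$.
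\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (i), for every $E\ge1$,
\begin{equation}\label{eq:tail}
 \PP(\Sing f\text{ has a closed point of degree}>E)\le 2\sum_{e>E}\lambda_e+O(\exp(-cn))=O(q^{-E}+\exp(-cn)).
\end{equation}
Take $E=\lfloor n^{1/4}/2\rfloor$, and let $S$ be the set of saturated points of $\Sing f$ of degree at most $E$. It suffices to estimate $\PP(S=\emptyset)$. Write $\deg\Gamma$ for the total degree of $\Gamma\subseteq S$. If $S$ contains a point $P$, we may pair each $\Gamma\not\ni P$ with $\Gamma\cup\{P\}$. This shows that
\[
 \Bigl|1_{S=\emptyset}-\sum_{\Gamma\subseteq S,\ \deg\Gamma\le E}(-1)^{|\Gamma|}\Bigr|\le\#\{\Gamma\subseteq S:E<\deg\Gamma\le2E\}.
\]
We take expectations with (ii). There are at most $4^E$ degree sequences, so the errors total $O(\exp(-cn))$. Up to this error, the signed sum has mean equal to the sum of the coefficients of $z^0,\dots,z^E$ in $\exp(-\sum_e\lambda_ez^e)=\prod_{j\ge1}(1-zq^{-j})$. The right side has mean at most the sum of the coefficients of $z^{E+1},\dots,z^{2E}$ in
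\begin{equation}\label{eq:euler}
 \exp\Bigl(\sum_e\lambda_ez^e\Bigr)=\prod_{j\ge1}(1-zq^{-j})^{-1}=\sum_{r\ge0}\frac{q^{-r}z^r}{(1-q^{-1})\cdots(1-q^{-r})}.
\end{equation}
In both series the coefficient of $z^r$ is $O(q^{-r})$, and the theorem follows.
\end{proof}

We now collect the tools for Proposition~\ref{prop:universal}. Given a finite list $z_1,\dots,z_M$ of vectors, put
\[
 \Phi(V)=L\dim V+\#\{j:z_j\notin V\},
\]
and call a subspace that minimizes $\Phi$ a \emph{core} of the list. The following lemma is also proved in Section~\ref{sec:lo}.

\begin{lemma}\label{lem:linear}
\textup{(a)} A list contains $L$ disjoint bases of each of its cores.

\textup{(b)} If a list is enlarged, each of its cores lies in a core of the new list.

\textup{(c)} Suppose a list contains $L$ disjoint bases of a space of dimension $h\le n^2$, and spans a space of dimension at least $h+\gamma$, where $\gamma\ge0$. If the $\xi_j$ are independent and $\alpha$-dense, every atom of $\sum_j\xi_jz_j$ is at most $(1+1/n)q^{-h}\theta^\gamma$. When $h=0$ it is at most $\theta^\gamma$.
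\end{lemma}

The case $h=0$ is Odlyzko's lemma \cite{Odl88}. We apply the lemma to the following coefficients. Let $I\subseteq[n]$ and $i\notin I$, and let $m$ be a monomial of degree $d-1$ in the variables $x_I$. The coefficient of $x_im$ occurs in $\partial_if$, multiplied by $m$, and in no other $\partial_jf$ with $j\notin I$. We call these the \emph{$I$-private} coefficients of $\partial_if$. If $x_o=1$ for some $o\in I$, the values $m(x)$ include all quadratic monomials in $x_I$.

The next lemma is a weighted form of the exposure argument in \cite{Poo04}. The degree of an algebraic set is the sum of the degrees of its irreducible components.

\begin{lemma}\label{lem:bezout}
Let $Z$ be an affine algebraic set of dimension at most $m$ and degree at most $\Delta$, and let $\mathcal E$ be any subset of $Z$. Let $G_1,\dots,G_l$ be random polynomials of degree at most $\delta$, where $\delta\ge1$. Suppose that $\PP(G_j(x)=0\mid G_1,\dots,G_{j-1})\le\rho_j$ for all $x\in\mathcal E$. Then the probability that $Z\cap\{G_1=\dots=G_l=0\}$ has a component of dimension at least $r$ meeting $\mathcal E$ is at most
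\[
 \Delta\,\delta^{m-r}\sum_{S\subseteq[l],\ |S|\le m-r}\ \prod_{j\notin S}\rho_j.
\]
\end{lemma}

\begin{proof}
On this event there is a chain $Z_0\supseteq\dots\supseteq Z_l$, with $Z_0$ a component of $Z$ and $Z_j$ a component of $Z_{j-1}\cap\{G_j=0\}$, such that $Z_l$ meets $\mathcal E$ and $\dim Z_l\ge r$. The set $S$ of steps at which the dimension falls has size at most $m-r$.

Fix $S$. Let $w_j$ be the sum of $\deg Z_j$ over the chains of length $j$ that follow this pattern and meet $\mathcal E$. If $j\in S$, then $w_j\le\delta w_{j-1}$ by B\'ezout's inequality. If $j\notin S$, a chain continues only if $G_j$ vanishes at a chosen point of $Z_{j-1}\cap\mathcal E$, so $\mathbb E w_j\le\rho_j\mathbb E w_{j-1}$. Now apply Markov's inequality to $w_l$ and sum over $S$.
\end{proof}

Call a subspace $W$ of $K=\F_{q^e}$ \emph{generating} if it is not contained in $yK'$ for any $y\in K$ and any proper subfield $K'\supseteq\F_q$.

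\begin{lemma}[Linear Kneser theorem]\label{lem:kneser}
If $X,W\subseteq K$ are non-zero subspaces and $W$ is generating, then $XW=K$ or $\dim XW\ge\dim X+\frac12\dim W$.
\end{lemma}

\begin{proof}
Let $K'$ be the field $\{y:yXW\subseteq XW\}$. The theorem of \cite{HLX02}, applied to $XK'$ and $WK'$, states that $\dim XW\ge\dim XK'+\dim WK'-\dim K'$. If $K'\ne K$, then $\dim WK'\ge2\dim K'$.
\end{proof}

\subsection{Rich points}\label{sec:rich}

Put
\[
 s_0=\lfloor n^{0.6}\rfloor,\qquad s=n-3s_0+1,\qquad H=\lceil n^{1.001}\rceil,\qquad D=q^H.
\]
Fix $o\in[n]$ and work in the chart $x_o=1$, which is a copy of $\A^{n-1}$. Let $F$ be the restriction of $f$ to this chart. For $J\subseteq[n]\setminus\{o\}$ with $|J|=s$, let $g_J$ be the sum of the terms of $F$ that have degree at most $3$ and involve only the variables $x_J$.

\begin{proposition}\label{prop:interpolation}
There is a polynomial $P_J$ in $x_J$, of degree at most $5D$, that depends only on $g_J$ and on auxiliary random variables independent of $f$, and has the following property. With probability $1-O(4^{-n})$, it is non-zero and vanishes at every point of $\Sing f$ in the chart.
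\end{proposition}

\begin{proof}
Write $F=g_0+F'$ with $g_0=g_J$. For a polynomial $G$, let $\mathbf jG=(G,(\partial_iG)_{i\in J})$, a vector with $s+1$ entries. The singular points in the chart are the solutions of $\mathbf jg_0=-\mathbf jF'$ on
\[
 X=\{\partial_iF'=0\text{ for all }i\notin J\cup\{o\}\}.
\]
Every component of $X$ has dimension at least $s$. Let $X'$ be the union of those of dimension exactly $s$. It depends only on $F'$ and has degree at most $d^n$.

\emph{Step 1: components of excess dimension.} Fix $H$ quadratic monomials in $x_J$, and let $P'$ be the product of all their non-zero $\F_q$-linear combinations. Then $P'\ne0$ and $\deg P'\le2D$. At a point where $P'\ne0$ the $H$ monomials take linearly independent values. Apply Lemma~\ref{lem:bezout} to the $n-1-s$ equations of $X$, using their $(J\cup\{o\})$-private coefficients, with $r=s+1$ and $\rho_j=\theta^H$. Except with probability $(2d)^n\theta^H$, the polynomial $P'$ vanishes on $X\setminus X'$.

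\emph{Step 2: interpolation.} On a variety of pure dimension $s$ and degree $\Delta$, the polynomials of degree at most $m$ span a space of functions of dimension at most $\Delta\binom{m+s}{s}$ \cite{Cha89}. Consider the map
\[
 \pi:X'\to\A^{2s+1},\qquad \pi(x)=(x_J,-\mathbf jF'(x)).
\]
The polynomials of degree at most $D$ pull back under $\pi$ to a space of dimension at most $M=d^n(2dD)^s$.

Let $N=4^nM$, and let $g_1,\dots,g_N$ be copies of $g_0$, independent of each other and of $f$. For a polynomial $\Theta$ of degree at most $D$ in $2s+1$ variables, the identity $\Theta(x_J,\mathbf jg_i(x_J))\equiv0$ imposes at most $(3D+1)^s$ linear conditions. Since $\log D$ is much larger than $n\log n$,
\[
 \binom{D+2s+1}{2s+1}\ge\Bigl(\frac D{2n}\Bigr)^{2s+1}>N(3D+1)^s.
\]
So we can choose $\Theta\ne0$ over $\F_q$, depending only on $g_1,\dots,g_N$, that satisfies this identity for $1\le i\le N$. Put $P''=\Theta(x_J,\mathbf jg_0(x_J))$ and $P_J=P'P''$.

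\emph{Step 3: $P''$ vanishes at the singular points on $X'$.} Condition on $F'$. For $0\le i\le N$ let
\[
 Y_i=\{\pi(x):x\in X',\ \mathbf jg_i(x_J)=-\mathbf jF'(x)\}.
\]
Call $i$ \emph{exceptional} if some polynomial of degree at most $D$ vanishes on all $Y_{i'}$ with $i'\ne i$ but not on $Y_i$. Polynomials witnessing this for different $i$ have linearly independent pull-backs, so at most $M$ indices are exceptional. By exchangeability, $0$ is exceptional with probability at most $M/(N+1)\le4^{-n}$. Our $\Theta$ vanishes on $Y_1,\dots,Y_N$. If $0$ is not exceptional, it also vanishes on $Y_0$, which is the claim.

\emph{Step 4: $P''$ is non-zero.} Condition on $\Theta$. Let $K$ have degree $2H$ over $\F_q$, so that $|K|=D^2$, and choose $y\in K^J$ uniformly and independently. Apply Lemma~\ref{lem:inverse} to the homogenization of $g_0$, a cubic form in $s+1$ variables. The set of vectors violating its conclusion is invariant under scaling, so it contains $(1,y)$ with probability at most $1/D$. For every other $y$, the vector $\mathbf jg_0(y)$ takes each value with probability at most $2|K|^{-s-1}$; here we use that Euler's identity determines the remaining derivative. The Schwartz--Zippel lemma on $K^{2s+1}$ gives
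\[
 \PP(P''=0)\le\PP\bigl(\Theta(y,\mathbf jg_0(y))=0\bigr)\le\frac1D+\frac{2D}{|K|}=\frac3D.\qedhere
\]
\end{proof}

With probability $1-O(n2^{-n})$ the conclusion of Proposition~\ref{prop:interpolation} holds for all $o$ and $J$.

For every rich point there are $o\in I\subseteq[n]$ with $|I|=s_0$, $x_o=1$ and $\dim W_{I\setminus\{o\}}^2\ge n^{1.01}/2$. Fix $o$ and $I$, and condition on the auxiliary variables and on the $g_J$ with $J\cap I=\emptyset$. Suppose the corresponding $P_J$ are all non-zero. On a component of their common zero set, no $s$ coordinates outside $I$ are algebraically independent. That set therefore has dimension at most $(s-1)+(s_0-1)=n-1-2s_0$. Taking $2s_0$ general $\Omega$-linear combinations of the $P_J$, we enclose it in an algebraic set $Z$ of dimension at most $n-1-2s_0$ and degree at most $(5D)^{2s_0}$.

We have not exposed the coefficients of $x_ix_ax_bx_o^{d-3}$ with $i\notin I$ and $a,b\in I\setminus\{o\}$. These are $I$-private. Apply Lemma~\ref{lem:bezout} to $Z$ and the $n-s_0$ equations $\partial_iF=0$, $i\notin I$. The probability that they have a solution on $Z$ with $\dim W_{I\setminus\{o\}}^2\ge n^{1.01}/2$ is at most
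\[
 (5D)^{2s_0}(2d)^n\,\theta^{s_0n^{1.01}/2}\le\exp(-n^{1.6}).
\]
Summing over $o$ and $I$, we find that $\Sing f$ contains a rich point with probability $O(\exp(-cn))$.

\subsection{Unsaturated points}\label{sec:unsaturated}

We express a point that is not rich in terms of a few of its coordinates. For unsaturated points there turn out to be too few such expressions.

Let $x\in K^n$ represent a point that is not rich, with $x_o=1$. Start with $I=\{o\}$ and a core $V$ of the list of quadratic monomials in $x_I$, and put $\Psi=\Phi(V)+\dim V$. For each $i\notin I$ choose a core $V_i\supseteq V$ of the list for $I\cup\{i\}$, with corresponding value $\Psi_i$. If some $\Psi_i$ exceeds $(1+n^{-0.55})\Psi$, replace $(I,V)$ by $(I\cup\{i\},V_i)$ and repeat. Since
\[
 1\le\Psi\le(L+1)\dim W_I^2\le(L+1)n^2,
\]
the process stops with $|I|\le n^{0.6}$. At that stage put
\[
 h=\dim V,\qquad k=\dim W_I^2,\qquad t=\lfloor kn^{-0.54}\rfloor,\qquad\gamma=\lceil kn^{-0.3}\rceil.
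\]
We have $h\le k<n^{1.01}$. Because $V$ minimizes $\Phi$ for the smaller list,
\[
 \dim(V+x_iW_I)-h\le\dim V_i-h+\#\{a\in I:x_ix_a\notin V_i\}\le\Psi_i-\Psi\le(L+1)kn^{-0.55}.
\]
The left side is an integer, so it is at most $t$.

Since $\dim W_I\ge\sqrt k>t$, we can fix $t+1$ linearly independent coordinates in $I$. Fix also $h$ quadratic monomials in $x_I$ whose values form a basis of $V$. For each $i\notin I$ we then have
\begin{equation}\label{eq:formula}
 x_i=Q_i(x_I)/\ell_i(x_I),
\end{equation}
where $Q_i$ is an $\F_q$-combination of the $h$ monomials and $\ell_i$ is a non-zero combination of the $t+1$ coordinates, with leading coefficient $1$. There are at most $q^{h+2t}$ such \emph{formulas} $(Q,\ell)$.

Let $W=W_{[n]}$, which is generating since it contains $1$. For $B\supseteq I$ put
\[
 X_B=\{y\in K:yW_B\subseteq W^2\},\qquad X=X_{[n]},
\]
so that $W\subseteq X\subseteq X_B\subseteq W^2$ and $XW=W^2$. We shall consider three cases, and in each we choose a set $B\supseteq I$ with $|B\setminus I|\le4\gamma$. The \emph{shape} of $x$ consists of the case, the data $o,k,I,B$, the chosen coordinates and monomials, and in Case 2 a further list of at most $2k$ monomials. Call a factor \emph{negligible} if it is $\exp(O(\gamma n^{0.9}))$. For given $k$, the number of shapes is negligible, and so are $q^{tn}$, $q^{k|I|}$ and $q^{\gamma|B|}$.

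Fix a shape and a \emph{description}, by which we mean an expression of all $x_i$ with $i\notin I$ as rational functions of $x_I$, with numerators and a common denominator of degree $O(n)$. Substitute these into the equations $\partial_if=0$, $i\notin I$, and clear denominators. We obtain equations of degree $O(n)$ in $|I|-1$ unknowns. Let $\mathcal E$ be the set of $x_I$ for which the description gives a point of the fixed shape. By Lemma~\ref{lem:linear}, the $I$-private coefficients allow $\rho_i=(1+1/n)q^{-h}$ in Lemma~\ref{lem:bezout}. Hence, up to a negligible factor,
\begin{equation}\label{eq:description}
 \PP(\Sing f\text{ has a point with this shape and description})\le q^{-h(n-|I|)}.
\end{equation}
By \eqref{eq:formula}, $q^{(h+2t)(n-|I|)}$ descriptions suffice. Thus the union bound is critical up to a negligible factor. In each case we gain a further factor $\exp(-c\gamma n)$.

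\emph{Case 1: $\dim W^2\ge h+\gamma$.} Add at most $2\gamma$ indices to $I$ to obtain $B$ with $\dim W_B^2\ge h+\gamma$. In Lemma~\ref{lem:bezout}, take first the equations with $i\notin B$, using their $B$-private coefficients. Then take those with $i\in B\setminus I$, using their $I$-private coefficients. No equation involves the coefficients reserved for a later one. For $i\notin B$ we now have $\rho_i=(1+1/n)q^{-h}\theta^\gamma$, so \eqref{eq:description} improves by the factor $\theta^{\gamma(n-|B|)}$.

\emph{Case 2: $\dim W^2<h+\gamma$ and $\dim X\le h-\gamma$.} Add at most $2\gamma$ indices to $I$ so that $W_B^2=W^2$. Add at most $2\gamma$ more, each lowering $\dim X_B$, so that $\dim X_B\le h-\gamma$. Include in the shape a list of quadratic monomials in $x_B$ that gives a basis of $W^2$.

Fix the formulas for $i\in B\setminus I$. Any other formula $(Q,\ell)$ that is used must have its value in $X_B$. For given $x_I$, at most $q^{h-\gamma+2t}$ formulas do so. The set of these formulas is determined by which of the equations
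\[
 Q\,x_b=\ell\,Q'
\]
hold at $x_I$, where $b\in B$ and $Q'$ is a combination of the listed monomials. After substitution these are at most $n\exp(O(k))$ polynomial equations of degree $O(n)$ in $x_I$. By \cite{RBG01}, $M$ polynomials of degree at most $\delta$ in $m$ variables have at most $\binom{M\delta+m}{m}$ zero patterns, over any field. So the number of possible sets of formulas is negligible, and the number of descriptions needed falls by the factor $q^{-\gamma(n-|B|)}$.

\emph{Case 3: $\dim W^2<h+\gamma$, $\dim X>h-\gamma$ and $W^2\ne K$.} Here $\dim XW-\dim X\le2\gamma-2$, so Lemma~\ref{lem:kneser} gives $1\le\dim W\le4\gamma-4$. In particular $\gamma\ge2$, whence $k>n^{0.3}$ and $h>k-\gamma\ge5\gamma$. Obtain $B$ by adding to $I$ the indices of a basis of $W$. Describe the coordinates outside $B$ as linear combinations of that basis. Each has at most $q^{4\gamma}\le q^{h-\gamma}$ options, which gives the same gain as in Case 2.

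Summing over $k<n^{1.01}$, we see that $\Sing f$ contains a point in one of the three cases with probability $O(\exp(-cn))$.

Every other point that is not rich has $W^2=K$ and $k\le e\le h+\gamma-1<2n^{1.01}$. Its $I$-private coefficients give
\[
 \rho(P)\le3q^{-h(n-|I|)}\le3q^{-en+(\gamma-1)n+en^{0.6}}\le q^{-en+2en^{0.7}},
\]
so it is not unsaturated.

\subsection{Semi-saturated points}\label{sec:semi}

Each of these points has $e\le2n^{1.01}$ and $\rho(P)\le q^{-en+2en^{0.7}}$, so it is enough to count them. For $e\le n^{1/4}$ there are at most $\exp(-cn)q^{en}$ by \eqref{eq:spread}, and $en^{0.7}=o(n)$.

For $e>n^{1/4}$, fix $o$ and write the part of $f$ divisible by $x_o^{d-3}$ as $x_o^{d-3}g$. If $x_o\ne0$ and we condition on the rest of $f$, then singularity at $x$ prescribes $g(x)$ and $\nabla g(x)$. By Lemma~\ref{lem:inverse} there are at most $nq^{en-en^{0.72}}$ semi-saturated points of degree $e$. Their total probability is at most $q^{-en^{0.71}}$, which is $O(\exp(-cn))$ when $e\ge n^{0.3}$.

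In the range $n^{1/4}<e<n^{0.3}$ we use one more bound. The proofs of \eqref{eq:spread} and Lemma~\ref{lem:spread} need only $e=o(n)$. So these semi-saturated points are not spread, and their number is at most
\[
 q^{en}\min\bigl(\exp(-cn),\,nq^{-en^{0.72}}\bigr)\le nq^{en}\exp(-cn/2)\,q^{-en^{0.72}/2}.
\]
Their total probability is again exponentially small. Summing over $e$ completes the proof of Proposition~\ref{prop:universal}(i).

\subsection{Tuples of saturated points}\label{sec:tuples}

We prove Proposition~\ref{prop:universal}(ii). Let $A=\prod_j\F_{q^{e_j}}$ and $e=\dim A\le n^{1/4}$. Each tuple in question has $\prod_j\lambda_{e_j}^{-1}$ representatives $x\in A^n$. A spread $x$ always represents distinct spread points of the required degrees. By \eqref{eq:spread} and Lemma~\ref{lem:spread}, the spread $x$ contribute $\prod_j\lambda_{e_j}+O(\exp(-cn))$.

Now suppose that $x$ represents distinct spread points but is not itself spread. Let $W$ be the span of its coordinates, let $V$ be a core of the list of coordinates, and put $h=\dim V$. At most $\Phi(V)\le Le$ coordinates lie outside $V$. Since each component of $x$ is spread, $V$ projects onto each factor of $A$. Hence $V\otimes\Omega$ contains a unit $u$ of $A\otimes\Omega=\Omega^e$. Let $I$ index $L$ disjoint bases of $V$ together with a basis of $W$, so that $|I|\le(L+1)e$. The monomials of degree $d-1$ in $x_I$ span $W^{d-1}$ and contain $L$ disjoint bases of $V^{d-1}$. Multiplication by $u$ shows that $\dim V^{d-1}\ge h$ and $\dim W^{d-1}\ge\dim W^2\ge\dim W$.

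If $V=A$, the $I$-private coefficients show that $x$ is singular with probability at most $3q^{-e(n-|I|)}=q^{-en+o(n)}$. By \eqref{eq:spread}, these $x$ contribute $O(\exp(-cn))$.

If $V\ne A$, we claim that $\dim W^2>h$. Otherwise $V=W$ and $u^{-1}(W\otimes\Omega)$ is a subalgebra of $\Omega^e$. It separates the $e$ distinct geometric points, so it is all of $\Omega^e$, a contradiction. Lemma~\ref{lem:linear} now bounds the probability that $x$ is singular by $3(q^{-h}\theta)^{n-|I|}$. There are at most $q^{e^2}$ spaces $V$, and each is a core for at most $((n+1)q^e)^{Le}q^{hn}=q^{hn+o(n)}$ vectors $x$. The contribution is again $O(\exp(-cn))$. \qed

\section{Littlewood--Offord Theorems}\label{sec:lo}

It remains to prove the three lemmas that were postponed. Their proofs use nothing from Section~\ref{sec:reduction} except Lemma~\ref{lem:kneser}.

Suppose that $z_1,\dots,z_M$ lie in a finite vector space $V$ and that the $\xi_j$ are independent and $\alpha$-dense. For a linear functional $T$ on $V$, put $\wt T=\#\{j:T(z_j)\ne0\}$. Fourier inversion gives, for each $b\in V$,
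\begin{equation}\label{eq:fourier}
 \Bigl|\,|V|\,\PP\Bigl(\sum_j\xi_jz_j=b\Bigr)-1\Bigr|\le\sum_{T\ne0}\theta^{\wt T}.
\end{equation}

\subsection{Linear Sums}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
(a) Let $V$ be a core. By minimality, each subspace of codimension $r$ in $V$ omits at least $Lr$ of the $z_j$ that lie in $V$. By Edmonds' base packing theorem \cite{Edm65}, this condition is equivalent to the existence of $L$ disjoint bases.

(b) We have $\Phi(V+V')+\Phi(V\cap V')\le\Phi(V)+\Phi(V')$. If $V$ is a core, then $\Phi(V+V')\le\Phi(V')$ for all $V'$. This inequality persists when the list is enlarged. Take $V'$ to be a core of the new list.

(c) Let $V$ be the space with $L$ disjoint bases. Choose at least $\gamma$ further vectors that are independent modulo $V$, and condition on the coefficients of all vectors other than these and the bases. The value of the sum modulo $V$ prescribes at least $\gamma$ coefficients, which costs a factor $\theta^\gamma$. Let $\wt_jT$ be the weight of a functional $T$ on the $j$-th basis. By the inequality of arithmetic and geometric means,
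\[
 \sum_T\prod_{j=1}^L\theta^{\wt_jT}\le\frac1L\sum_{j=1}^L\sum_T\theta^{L\wt_jT}=(1+(q-1)\theta^L)^h\le1+\frac1n.
\]
Now apply \eqref{eq:fourier} to the sum over the bases.
\end{proof}

\subsection{Derivatives at Spread Points}

\begin{proof}[Proof of Lemma~\ref{lem:spread}]
We assume only that $e=o(n)$. The coordinates of $x$ span $A$, so the $e$ geometric points given by $x$ are linearly independent. After a linear change of variables over $\Omega$ they become coordinate points. Singularity at all of them then means that the coefficients of $x_i^{d-1}x_j$ vanish for $i\le e$ and $j\le n$. These monomials are distinct because $d\ge3$. So the linear map $f\mapsto(f(x),\nabla f(x))$ has rank $en$.

A functional on its image sends the monomial with indices $a_1,\dots,a_d$ to
\[
 T(a_1,\dots,a_d)=\Tr\Bigl(v_0x_{a_1}\cdots x_{a_d}+\sum_{j=1}^dv_{a_j}\prod_{l\ne j}x_{a_l}\Bigr)
\]
for some $v_0,\dots,v_n\in A$, where $\Tr$ is the trace to $\F_q$. By \eqref{eq:fourier} it suffices to show that a non-zero array $T$ has at least $(n/4)^{d-1}$ non-zero entries.

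A non-zero $r$-linear form on $A$ is non-zero on at least $(n/4)^r$ tuples of coordinates of $x$. This follows from the definition of spread by choosing one argument at a time. If $v_a=\phi(x_a)$ for all $a\in[n]$ and some linear map $\phi$, then $T$ comes from a $d$-linear form on $A$, and we are done. Otherwise there is a $z\in\F_q^n$ with $\sum z_ax_a=0$ and $y=\sum z_av_a\ne0$. Then
\[
 \sum_az_aT(a,a_2,\dots,a_d)=\Tr(yx_{a_2}\cdots x_{a_d}),
\]
and the right side is non-zero for at least $(n/4)^{d-1}$ tuples.
\end{proof}

\subsection{The Inverse Theorem}

Let $K=\F_{q^e}$ and $R=K[\eps]/(\eps^2)$. We shall encode a point together with a tangent vector as an element of $R^n$, and so we need a Kneser theorem for $R$. Its proof uses Hamidoune's isoperimetric method \cite{Ham96}.

\begin{lemma}\label{lem:dual}
Let $1\le\gamma\le e/20$. Let $U\subseteq R$ be a subspace whose image $W$ in $K$ is generating and has dimension greater than $8\gamma$. Suppose some subspace $X$ containing a unit satisfies $\dim XU\le\dim X+2\gamma$ and $XU\ne R$. Then $U\subseteq(1+\eps\kappa)K$ for some $\kappa\in K$.
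\end{lemma}

\begin{proof}
Dividing by a unit, we may assume that $1\in U$, and we must show that $U\subseteq K$. For a subspace $Y$, let $Y_0$ be its image in $K$, let $Y_1=\{b\in K:\eps b\in Y\}$, and put $\partial Y=\dim YU-\dim Y$. We have $\dim Y=\dim Y_0+\dim Y_1$ and $(YU)_j\supseteq Y_jW$. If $\partial Y\le4\gamma$, Lemma~\ref{lem:kneser} therefore gives, for $j=0,1$,
\begin{equation}\label{eq:pieces}
 Y_j=0,\qquad\text{or}\qquad Y_jW=K\ \text{ and }\ \dim Y_j\ge e-4\gamma.
\end{equation}
In particular the given $X$ has $X_1=0$. Replace it by a non-zero subspace $X$ with $X_1=0$ for which $\partial X$ is minimal and, subject to this, $\dim X$ is maximal. Then $\partial X\le2\gamma$ and $e-4\gamma\le\dim X\le e$.

Let $u\in U$ be a unit. We have $\dim(X+uX)\le\dim XU\le e+2\gamma<2(e-4\gamma)$, so $X\cap uX\ne0$. The function $\partial$ is submodular, so
\[
 \partial(X+uX)+\partial(X\cap uX)\le2\partial X\le4\gamma.
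\]
By \eqref{eq:pieces} and the dimension bound, $(X+uX)_1=0$. Both $X+uX$ and $X\cap uX$ thus compete with $X$, and both must attain the minimum. Maximality gives $uX=X$.

Since $U$ is spanned by units, $X$ is a module over the algebra generated by $U$. That algebra meets $\eps K$ trivially, because $X_1=0$ and $X$ contains a unit. For each of its elements $y$ we have $y^{q^e}-y\in\eps K$, hence $y=y^{q^e}\in K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inverse}]
Put $\gamma=\lceil en^{-0.2}\rceil$.

\emph{Step 1: typical vectors.} Call $x\in K^n$ \emph{typical} if it has the following properties.
\begin{itemize}
\item[(T1)] Any $n^{3/4}$ or more coordinates span a space of dimension greater than $\sqrt e$.
\item[(T2)] Any $n/4$ or more coordinates span a generating space of dimension greater than $8\gamma$.
\item[(T3)] For each $y\in K^\times$, we have $\Tr(yx_ax_b)\ne0$ for at least $n^{1.95}$ pairs $(a,b)$.
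\end{itemize}
Let $x$ be uniform. A given set of $m$ coordinates spans dimension at most $r$ with probability at most $2^mq^{-(e-r)(m-r)}$. It fails to be generating with probability at most $eq^eq^{-em/2}$. By the union bound, (T1) and (T2) hold except with probability $q^{-en^{0.74}}$.

Suppose that (T2) holds and (T3) fails for $y$. At least $n/2$ rows of the matrix $(\Tr(yx_ax_b))$ have at most $2n^{0.95}$ non-zero entries. Among them is a set $S$ of $\gamma$ rows for which the $x_a$ are linearly independent. For fixed $y$, $S$ and linearly independent $x_S$, the submatrix with $a\in S$ and $b\notin S$ is uniform. It is this sparse with probability at most $q^{-\gamma n/2}$. There are at most $q^en^\gamma$ choices of $y$ and $S$. Altogether, $x$ is typical except with probability $q^{-en^{0.73}}$.

\emph{Step 2: Fourier expansion.} Let $x$ be typical. By Euler's identity, $(g(x),\nabla g(x))$ lies in a $K$-hyperplane of $K^{n+1}$, which has size $q^{en}$. The functionals on this hyperplane are indexed by $(v_0,v)\in K^{n+1}$ modulo $K\cdot(-3,x)$. Put $u_i=x_i+\eps v_i\in R$ and $\tau(a+\eps b)=\Tr(v_0a+b)$. The functional sends the monomial with indices $a,b,i$ to
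\[
 T(a,b,i)=\tau(u_au_bu_i).
\]
The bilinear form $\tau(uu')$ on $R$ is non-degenerate.

Choose $C$ with $\theta^C\le q^{-2}$, and call $T$ \emph{light} if $\wt T\le Cen$. The other functionals contribute at most $q^{-en}$ to \eqref{eq:fourier}.

Call $T$ \emph{radial} if, for some $\kappa\in K$, we have $v_i=\kappa x_i$ for all but at most $n^{0.9}$ indices $i$. We can then choose the representative so that $v$ has support $Z$ with $|Z|\le n^{0.9}$. If $v_0\ne0$, then (T1) and (T3) show that $\Tr(v_0x_ax_bx_i)\ne0$ for at least $n^{2.95}/2$ triples. At most $3n^{2.9}$ of these meet $Z$, so $T$ is not light. If $v_0=0$, then $T(a,b,i)=\Tr(v_ix_ax_b)$ for $i\in Z$ and $a,b\notin Z$, so $\wt T\ge|Z|n^{1.95}/3$. The non-zero light radial functionals thus contribute at most
\[
 \sum_{z\ge1}\bigl(nq^e\theta^{n^{1.95}/3}\bigr)^z=o(1).
\]
It is now enough to show that at most $q^{en-\gamma n/3}$ typical vectors $x$ admit a light functional that is not radial. We do this by counting the vectors $u$.

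\emph{Step 3: side information.} Call a pair $\{a,b\}$ of distinct indices \emph{good} if $T(a,b,i)\ne0$ for at most $n^{3/4}$ values of $i$, and \emph{bad} otherwise. Since $T$ is light, there are $O(en^{1/4})$ bad pairs.

Reorder the indices so that, for every $\kappa\in K$, at least $n^{0.9}/3$ indices $i\le n/2$ have $v_i\ne\kappa x_i$. A random order achieves this, since $T$ is not radial and only the at most $n$ values $\kappa=v_i/x_i$ need to be checked. Define
\[
 V_i=\spn\{u_au_b:a<b<i,\ \{a,b\}\text{ good}\},\qquad U_i=\spn\{u_a:a<i,\ \{a,i\}\text{ good}\}.
\]
Then $V_{i+1}=V_i+u_iU_i$. Put $h_i=\dim V_i$ and $t_i=h_{i+1}-h_i$, so that $\sum t_i\le2e$. Call $i$ \emph{irregular} if $i\le3n^{3/4}$, or $i$ lies in more than $n^{3/4}$ bad pairs, or $t_i>\sqrt e$, or $x_i=0$. There are $O(n^{3/4})$ irregular indices.

We fix the following information: $v_0$, the order, the bad pairs, the irregular indices, a list of at most $2e$ good pairs whose products give nested bases of the $V_i$, and the values $T(a,b,i)$ for the listed pairs and all $i$. Since the listed pairs are good, the number of possibilities is
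\[
 \exp\bigl(O((n+en^{3/4})\log n)\bigr)=q^{o(\gamma n)}.
\]
This information determines all $h_i$ and $t_i$. Together with $u_1,\dots,u_{i-1}$ it determines $V_i$ and $U_i$.

\emph{Step 4: choosing $u_i$.} An irregular $u_i$ has at most $q^{2e}$ options. Let $i$ be regular. The functional $\tau(u_i\,\cdot\,)$ is known on $V_i$, so there are at most $q^{2e-h_i}$ options. By (T1), $U_i$ has a subspace of dimension $t_i+1$ that maps injectively to $K$. Fix one. It contains a non-zero $y$, necessarily a unit, with $u_iy\in V_i$. So there are also at most $q^{h_i+t_i+1}$ options. Combining these bounds, the number of options is at most
\begin{equation}\label{eq:options}
 q^{e-|h_i-e|+t_i+1}.
\end{equation}

Suppose further that $i>n/2$, $|h_i-e|<\gamma$ and $t_i=0$. The unit $u_i$ then lies in $X=\{y\in R:yU_i\subseteq V_i\}$. By (T2), the image of $U_i$ in $K$ is generating and has dimension greater than $8\gamma$. By the choice of order, $U_i$ lies in no line $(1+\eps\kappa)K$. Since $\dim XU_i<e+\gamma$, Lemma~\ref{lem:dual} forces $\dim X\le e-\gamma$.

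At most $2\gamma=o(n)$ indices have $|h_i-e|<\gamma$ and $t_i>0$. So all but $o(n)$ of the indices $i>n/2$ have at most $q^{e-\gamma+t_i+1}$ options. Using \eqref{eq:options} for the other regular indices, we find that the number of vectors $u$ is at most
\[
 q^{o(\gamma n)}\cdot q^{en+2e+n+O(en^{3/4})-\gamma(n/2-o(n))}\le q^{en-\gamma n/3}.\qedhere
\]
\end{proof}

\section{Distribution of singular points and common zeros}

\subsection{The number of singular points}

Let $N_e$ be the number of closed points of degree $e$ in $\Sing f$. By Proposition~\ref{prop:universal} and the method of factorial moments, for fixed $E$ the variables $N_1,\dots,N_E$ converge jointly to independent Poisson variables with means $\lambda_1,\dots,\lambda_E$. By \eqref{eq:tail}, $|\Sing f|=\sum_eeN_e$ converges in law to a variable with generating function $\exp(\sum_e\lambda_e(z^e-1))$. Theorem~\ref{thm:count} now follows from \eqref{eq:euler}. \qed

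\subsection{Systems of forms}

To prove Theorem~\ref{thm:systems}, write the common degree as $d-1$ with $d\ge3$. Read $f_i$ for $\partial_if$, and the common zero set for $\Sing f$. The $I$-private coefficients of $f_i$ are those of its monomials in $x_I$. Sections~\ref{sec:unsaturated} and~\ref{sec:tuples} use nothing about $f$ beyond private coefficients and Lemma~\ref{lem:spread}. Three steps need to be replaced.

First, let $x\in A^n$ be spread, with $e=\dim A=o(n)$. For $y\ne0$, we have $\Tr(yx_{a_1}\cdots x_{a_{d-1}})\ne0$ for at least $(n/4)^{d-1}$ tuples. By \eqref{eq:fourier}, each $f_i(x)$ vanishes with probability $q^{-e}(1+O(\exp(-cn^2)))$. The $f_i$ are independent, so the analogue of Lemma~\ref{lem:spread} holds.

Second, suppose $x\in K^n$ satisfies (T3). Using the monomials $x_o^{d-3}x_ax_b$ with $x_o\ne0$, we get
\[
 \PP(f_i(x)=0)\le q^{-e}\bigl(1+q^e\theta^{n^{1.95}/2}\bigr).
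\]
Hence $\rho(P)\le2q^{-en}$, and Step 1 of the proof of Lemma~\ref{lem:inverse} supplies the count needed in Section~\ref{sec:semi}.

Third, at a rich point each $f_i$ vanishes with probability at most $\theta^{n^{1.01}}$. Apply Lemma~\ref{lem:bezout} to all $n$ equations on each chart $\A^{n-1}$. A rich common zero exists with probability at most $n(2d)^n\theta^{n^{1.01}}$.

Thus Proposition~\ref{prop:universal} holds for systems, and so do its two consequences. \qed

\subsection{Characteristic zero}

Fix two distinct values that the coefficients take with positive probability. For every prime $p$ not dividing their difference, the coefficients are $\alpha$-dense modulo $p$ for some $\alpha>0$. Integer forms with a common projective zero over $\mathbb C$ also have one over $\overline{\F}_p$. By Theorems~\ref{thm:main} and~\ref{thm:systems}, each probability in Corollary~\ref{cor:zero} therefore has lower limit at least $\prod_{j\ge1}(1-p^{-j})$. Letting $p\to\infty$ proves the corollary. \qed

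\begin{thebibliography}{99}

\bibitem{BS25} T. Browning and W. Sawin, \emph{Random Diophantine equations of large degree}, preprint, 2025.

\bibitem{BK12} A. Bucur and K. S. Kedlaya, \emph{The probability that a complete intersection is smooth}, J. Th\'eor. Nombres Bordeaux 24 (2012).

\bibitem{CJMS25} M. Campos, M. Jenssen, M. Michelen and J. Sahasrabudhe, \emph{The singularity probability of a random symmetric matrix is exponentially small}, J. Amer. Math. Soc. 38 (2025).

\bibitem{Cha89} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).

\bibitem{CRR90} L. S. Charlap, H. D. Rees and D. P. Robbins, \emph{The asymptotic probability that a random biased matrix is invertible}, Discrete Math. 82 (1990).

\bibitem{CTV06} K. P. Costello, T. Tao and V. Vu, \emph{Random symmetric matrices are almost surely nonsingular}, Duke Math. J. 135 (2006).

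\bibitem{Ebe22} S. Eberhard, \emph{The characteristic polynomial of a random matrix}, Combinatorica 42 (2022).

\bibitem{Edm65} J. Edmonds, \emph{Lehman's switching game and a theorem of Tutte and Nash-Williams}, J. Res. Nat. Bur. Standards 69B (1965).

\bibitem{FJSS23} A. Ferber, V. Jain, A. Sah and M. Sawhney, \emph{Random symmetric matrices: rank distribution and irreducibility of the characteristic polynomial}, Math. Proc. Cambridge Philos. Soc. 174 (2023).

\bibitem{GK10} L. Guth and N. H. Katz, \emph{Algebraic methods in discrete analogs of the Kakeya problem}, Adv. Math. 225 (2010).

\bibitem{Ham96} Y. O. Hamidoune, \emph{An isoperimetric method in additive theory}, J. Algebra 179 (1996).

\bibitem{HLX02} X.-D. Hou, K. H. Leung and Q. Xiang, \emph{A generalization of an addition theorem of Kneser}, J. Number Theory 97 (2002).

\bibitem{HSW26} X. Hu, Z. Song and X. Wu, \emph{Sharp singularity asymptotics for discrete random matrices}, arXiv:2609.39463.

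\bibitem{KK01} J. Kahn and J. Koml\'os, \emph{Singularity probabilities for random matrices over finite fields}, Combin. Probab. Comput. 10 (2001).

\bibitem{KKS95} J. Kahn, J. Koml\'os and E. Szemer\'edi, \emph{On the probability that a random $\pm1$-matrix is singular}, J. Amer. Math. Soc. 8 (1995).

\bibitem{Kom67} J. Koml\'os, \emph{On the determinant of $(0,1)$ matrices}, Studia Sci. Math. Hungar. 2 (1967).

\bibitem{Lvo26} N. Lvov, \emph{Universality results for random matrices over finite local rings}, arXiv:2601.10821.

\bibitem{Map10} K. Maples, \emph{Singularity of random matrices over finite fields}, arXiv preprint, 2010.

\bibitem{Odl88} A. M. Odlyzko, \emph{On subspaces spanned by random selections of $\pm1$ vectors}, J. Combin. Theory Ser. A 47 (1988).

\bibitem{Poo04} B. Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).

\bibitem{RBG01} L. R\'onyai, L. Babai and M. K. Ganapathy, \emph{On the number of zero-patterns of a sequence of polynomials}, J. Amer. Math. Soc. 14 (2001).

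\bibitem{She26} J. Shen, \emph{Quantitative universality for cokernels of matrices with symmetries}, arXiv:2601.09704.

\bibitem{Tik20} K. Tikhomirov, \emph{Singularity of random Bernoulli matrices}, Ann. of Math. 191 (2020).

\bibitem{Woo17} M. M. Wood, \emph{The distribution of sandpile groups of random graphs}, J. Amer. Math. Soc. 30 (2017).

\end{thebibliography}

\end{document}
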